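\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[colorlinks,citecolor=blue,linkcolor=red]{hyperref}
\usepackage[left=1.2in, right=1.2in, bottom=1.5in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Stable solutions in polytopes]{THE REGULARITY OF STABLE SOLUTIONS IN POLYTOPES\\ AND PIECEWISE $C^1$ DOMAINS UP TO DIMENSION NINE}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Omega\subset\R^n$, $n\le 9$, be a bounded Lipschitz polytope or, more generally, a piecewise $C^1$ Lipschitz domain. Let $u$ be a stable solution of the Dirichlet problem for $-\Delta u=f(u)$ in $\Omega$, with $f$ nonnegative and nondecreasing. We prove that $\|u\|_{C^\alpha(\overline\Omega)}\le C(\Omega)\|u\|_{L^1(\Omega)}$. This answers Brezis' question on extremal solutions in such domains, in the optimal range of dimensions. The previous boundary H\"older estimates needed a $C^{1,1}$ boundary and a convex $f$. In arbitrary bounded Lipschitz domains of any dimension, we show that extremal solutions have finite energy and that the Gidas--Spruck a priori bound holds for all subcritical exponents.
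\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^n$, $n\ge2$, be a bounded Lipschitz domain, and let $f\in C^1([0,\infty))$ be nondecreasing, with $f(0)>0$ and $f(t)/t\to\infty$ as $t\to\infty$. There is a number $\lambda^*\in(0,\infty)$ such that the problem $-\Delta u=\lambda f(u)$ in $\Omega$, $u=0$ on $\partial\Omega$, has a minimal bounded positive solution $u_\lambda$ if $0<\lambda<\lambda^*$, and no bounded solution if $\lambda>\lambda^*$. The increasing limit $u^*=\lim_{\lambda\uparrow\lambda^*}u_\lambda$ is called the extremal solution. Brezis \cite{B03} asked whether $u^*$ is bounded for $n\le9$, and Brezis--V\'azquez \cite{BV97} asked whether it always belongs to $H^1_0(\Omega)$. The restriction on the dimension is necessary: for $n\ge10$ and $f(t)=e^t$, one has $u^*=-2\log|x|$ in the unit ball. Partial answers were given in, e.g., \cite{CR75,N00,C10,Vi13}, and \cite{D11} is a general reference.

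In this paper, we ask what these questions require of the boundary. They concern a priori estimates for solutions $u\in C^2(\Omega)\cap C(\overline\Omega)$ of
\begin{equation}\label{eq.main}
\left\{\begin{aligned}
-\Delta u&=f(u),\quad u\ge0 &&\text{in }\Omega,\\
u&=0 &&\text{on }\partial\Omega,
\end{aligned}\right.
\end{equation}
which are \emph{stable}, meaning that
\begin{equation}\label{eq.stable}
Q(\xi):=\int_\Omega\big(|\nabla\xi|^2-f'(u)\xi^2\big)\ge0\qquad\text{for all }\xi\in H^1_0(\Omega).
\end{equation}
Cabr\'e--Figalli--Ros-Oton--Serra \cite{CFRS20} proved the interior H\"older estimate for $n\le9$ and $f\ge0$. They answered both questions when $\partial\Omega$ is $C^3$ and $f$ is convex. Cabr\'e \cite{C22} gave quantitative proofs, and Erneta \cite{E24} lowered the regularity of the boundary to $C^{1,1}$, again for convex $f$. In convex $C^1$ domains, moving planes reduce the $L^\infty$ bound to the interior estimate, and there the convexity of $f$ is not needed \cite{CFRS20}. To our knowledge, the problem has remained open in nonconvex polytopes and in $C^1$ domains, and for nonconvex $f$ even in smooth nonconvex domains. The known boundary arguments use second derivatives of $u$ up to $\partial\Omega$, whereas at a reentrant edge even $\nabla u$ is unbounded.

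Our main result covers all of these cases. From now on we assume that
\begin{equation}\label{eq.f}
f\in C^1([0,\infty)),\qquad f\ge0,\qquad f'\ge0.
\end{equation}
Piecewise $C^1$ domains are defined in Section \ref{sec.poly}. They include all bounded Lipschitz polytopes and all bounded $C^1$ domains.

\begin{theorem}\label{thm.holder}
Let $\Omega\subset\R^n$ be a bounded Lipschitz domain. Assume that either
\begin{itemize}
\item[(i)] $n\le9$ and $\Omega$ is piecewise $C^1$ or convex, or
\item[(ii)] $n\le3$.
\end{itemize}
Let $f$ satisfy \eqref{eq.f}. Then every stable solution of \eqref{eq.main} satisfies
\begin{equation}
\|u\|_{C^\alpha(\overline\Omega)}\le C\|u\|_{L^1(\Omega)},
\end{equation}
where $\alpha>0$ depends only on $n$ and the Lipschitz constant of $\Omega$, and $C$ only on $\Omega$.
\end{theorem}

We do not know whether this holds in every Lipschitz domain when $4\le n\le9$. The energy estimate, however, needs no restriction.

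\begin{theorem}\label{thm.energy}
Let $\Omega\subset\R^n$, $n\ge2$, be a bounded Lipschitz domain and let $f$ satisfy \eqref{eq.f}. Then every stable solution of \eqref{eq.main} satisfies
\begin{equation}
\|\nabla u\|_{L^2(\Omega)}+\|\partial_\nu u\|_{L^2(\partial\Omega)}\le C(\Omega)\|u\|_{L^1(\Omega)}.
\end{equation}
\end{theorem}

The condition $f'\ge0$ cannot be dropped from either theorem. For $f(t)=k(1-t)_+^2$ the solution is stable, lies between $0$ and $1$, and tends to $1$ in $\Omega$ as $k\to\infty$.

\begin{corollary}\label{cor.extremal}
Let $f$ satisfy \eqref{eq.f}, $f(0)>0$ and $f(t)/t\to\infty$. Then $u^*\in H^1_0(\Omega)$ in every bounded Lipschitz domain. If $\Omega$ is as in Theorem \ref{thm.holder}, then $u^*\in C^\alpha(\overline\Omega)\cap C^2(\Omega)$.
\end{corollary}

The proof of Theorem \ref{thm.energy} also applies to a second classical problem. Gidas--Spruck \cite{GS81a,GS81b} proved a priori bounds for positive solutions of subcritical equations in $C^1$ domains. In Lipschitz domains, McKenna--Reichel \cite{MR07} obtained such bounds below a smaller exponent that depends on the domain, and Dai--Qin \cite{DQ23} treated domains whose blow-ups are cones. What was missing is a Liouville theorem above an arbitrary Lipschitz graph; see \cite{EL82} for solutions of finite energy and \cite{BFS25} for graphs bounded from below.

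\begin{theorem}\label{thm.GS}
Let $p>1$ and $(n-2)p<n+2$.
\begin{itemize}
\item[(i)] Let $\Omega=\{x_n>\phi(x')\}$, where $\phi$ is globally Lipschitz on $\R^{n-1}$, and let $f(t)=t^p$. Then $u=0$ is the only solution of \eqref{eq.main} in $C^2(\Omega)\cap C(\overline\Omega)$.
\item[(ii)] Let $\Omega$ be a bounded Lipschitz domain. Let $G\in C(\overline\Omega\times[0,\infty))$ satisfy $G(x,t)/t^p\to a(x)>0$ uniformly on $\overline\Omega$ as $t\to\infty$. Then all nonnegative solutions $u\in H^1_0(\Omega)\cap L^\infty(\Omega)$ of $-\Delta u=G(x,u)$ satisfy $\|u\|_{L^\infty}\le C(\Omega,G)$.
\end{itemize}
\end{theorem}

The scheme of the proof of Theorem \ref{thm.holder} comes from the work of Cai--Zhuge \cite{CZ24} on nodal sets in polytopes. They use a monotonicity formula that is valid only where the domain is star-shaped, and show that in a polytope it can be carried to any point with a bounded number of changes of center, each costing a constant factor. We also borrow their vertical shift of the center and their summation over dyadic layers. For us, the monotonicity formula is replaced by the stability inequality with the test function $|x|^{(2-n)/2}x\cdot\nabla u$ of \cite{CFRS20}. Three further ingredients remove the smoothness of $\partial\Omega$ and the convexity of $f$. First, the energy in a thin boundary layer is a small multiple of the Rellich boundary integral (Lemma \ref{lem.layer}). Second, once the center is moved slightly below the boundary, the negative part of the radial derivative becomes an admissible test function (Lemma \ref{lem.onesided}). Third, the radial derivative controls $f(u)$ in the interior (Lemma \ref{lem.source}).

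\textbf{Notations.} We write $B(x,r)$ for open balls, $B_r=B(0,r)$, $\Sigma(y,r)=\partial\Omega\cap B(y,r)$ and $d(x)=\dist(x,\partial\Omega)$. The outer unit normal is $\nu$, and $t^-=\max\{-t,0\}$. Solutions are extended by zero outside $\Omega$, and volume integrals are taken over the part of the indicated set that lies in $\Omega$. In Sections \ref{sec.energy} and \ref{sec.decay}, the constants $C$ depend only on $n$, the Lipschitz constant $L$ and the constant $A$ in \eqref{eq.H}, unless stated otherwise. Subscripts indicate further dependence.

\textbf{Organizations.} Section \ref{sec.energy} contains the boundary energy estimate in Lipschitz domains. In Section \ref{sec.poly} we count the scales at which a polytope is far from a cone. In Section \ref{sec.decay} we show that the mean value of a stable solution decays uniformly at all boundary points. The theorems are proved in Section \ref{sec.final}, and the Rellich identity is justified in the Appendix.

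\section{Boundary energy in Lipschitz domains}\label{sec.energy}

\begin{definition}
A domain $\Omega$ is Lipschitz with constants $(L,r_0)$ if, for each $y\in\partial\Omega$, there are orthonormal coordinates in which $\Omega$ agrees in $B(y,2r_0)$ with $\{x_n>\phi(x')\}$ for an $L$-Lipschitz function $\phi$. For a Lipschitz epigraph we take $r_0=\infty$. We put $\ell=(1+L^2)^{-1/2}$, so that $\nu\cdot e_n\le-\ell$ in these coordinates.
\end{definition}

In this section, $u$ solves \eqref{eq.main} in such a domain and $f$ satisfies \eqref{eq.f}. The Caccioppoli inequality for $(u-t)_+$, with $t\downarrow0$, shows that $u\in H^1_{\rm loc}(\R^n)$. Also, $u\in W^{3,q}_{\rm loc}(\Omega)$ for every $q<\infty$. Set
\[
F(t)=\int_0^tf,\qquad W=|\nabla u|^2+uf(u),\qquad g=|\partial_\nu u|.
\]
By \eqref{eq.f}, we have $0\le F(u)\le uf(u)\le W$. The following identities are classical; see the Appendix.

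\begin{lemma}\label{lem.rellich}
We have $\partial_\nu u\in L^2_{\rm loc}(\partial\Omega)$. If $y\in\partial\Omega$, and the Lipschitz vector field $X$ and the $C^2$ function $\psi$ have compact support in $B(y,2r_0)$, then
\begin{gather}
\int_{\partial\Omega}(X\cdot\nu)g^2=\int\Big(-2f(u)X\cdot\nabla u+2\nabla u\cdot(DX)\nabla u-|\nabla u|^2\dv X\Big),\label{eq.rellich}\\
-\int_{\partial\Omega}\psi\,\partial_\nu u=\int\big(\psi f(u)+u\Delta\psi\big).\label{eq.green}
\end{gather}
\end{lemma}

For $y\in\partial\Omega$, define
\[
m(y,r)=r^{-n}\int_{B(y,r)}u,\qquad S(y,r)=\int_{\Sigma(y,r)}g^2.
\]

\begin{lemma}\label{lem.flux}
If $y\in\partial\Omega$ and $4r\le r_0$, then
\begin{gather}
S(y,r)\le\frac Cr\int_{B(y,2r)}W,\label{eq.Supper}\\
m(y,r)\le Cr^{2-n}\int_{\Sigma(y,4r)}g,\qquad r^{n-3}m(y,r)^2\le CS(y,4r).\label{eq.Slower}
\end{gather}
\end{lemma}

\begin{proof}
Assume $y=0$. Take $X=-\chi e_n$ in \eqref{eq.rellich}, where $\chi\in C_c^\infty(B_{2r})$, $\chi\ge0$, $\chi=1$ in $B_r$ and $|\nabla\chi|\le C/r$. Then $X\cdot\nu\ge\ell\chi$ and $-\int f(u)X\cdot\nabla u=\int F(u)\dv X$. This gives \eqref{eq.Supper}.

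Next, let $s=|x+re_n|/r$ and $\psi=(3-s)_+^k$, with $k=3+3(n-1)/\ell$. This function is supported in $\overline B_{4r}$. We have $s\ge\ell$ on $\overline\Omega\cap\overline B_{4r}$, so the singularity at $s=0$ plays no role, and
\[
\Delta\psi=\frac k{r^2}(3-s)_+^{k-2}\Big(k-1-(n-1)\frac{3-s}s\Big)\ge r^{-2}(3-s)_+^{k-2}\quad\text{in }\Omega.
\]
Since $s\le2$ in $B_r$ and $u,f(u)\ge0$, \eqref{eq.green} yields $r^{-2}\int_{B_r}u\le3^k\int_{\Sigma(0,4r)}g$. This is the first inequality in \eqref{eq.Slower}. The second follows by the Cauchy--Schwarz inequality.
\end{proof}

We now assume the interior estimate
\begin{equation}\label{eq.H}
\int_{B(x,s/4)}W\le As^{-n-2}\Big(\int_{B(x,s)}u\Big)^2\qquad\text{whenever }B(x,s)\subset\Omega,
\end{equation}
and show that it extends to the boundary.

\begin{lemma}\label{lem.layer}
Assume \eqref{eq.H}. If $y\in\partial\Omega$, $2r\le r_0$ and $0<\delta\le\frac1{16}$, then
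\begin{align}
\int_{B(y,r)\cap\{d<\delta r\}}W&\le C\delta r\,S(y,2r),\label{eq.layer}\\
\int_{B(y,r)\cap\{d\ge\delta r\}}W&\le C_\delta r^{n-2}m(y,2r)^2.\label{eq.bulk}
\end{align}
\end{lemma}

\begin{proof}
For $j\ge0$, let $h=h_j=2^{-j}\delta r$ and
\[
E_j=\{x\in\Omega\cap B(y,r):h/2\le d(x)<h\}.
\]
Choose a maximal $h/8$-separated set $\{x_i\}\subset E_j$, and let $y_i\in\partial\Omega$ be a closest point to $x_i$. Then $B(x_i,h/2)\subset\Omega\cap B(y_i,2h)$. By \eqref{eq.H} and \eqref{eq.Slower},
\[
\int_{B(x_i,h/8)}W\le Ch^{n-2}m(y_i,2h)^2\le Ch\,S(y_i,8h).
\]
The balls $B(x_i,h/8)$ cover $E_j$. The balls $B(y_i,8h)\subset B(x_i,9h)\subset B(y,2r)$ have bounded overlap. Hence $\int_{E_j}W\le Ch_jS(y,2r)$, and summation in $j$ gives \eqref{eq.layer}. For \eqref{eq.bulk}, cover the set by $C_\delta$ balls of radius $\delta r/4$ centered in it and apply \eqref{eq.H}.
\end{proof}

The small factor in \eqref{eq.layer} allows us to use Simon's absorption argument \cite[\S2.8]{S96}.

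\begin{lemma}\label{lem.absorb}
Assume \eqref{eq.H} and let $\kappa>0$. There is $\delta=\delta(n,L,A,\kappa)\in(0,\frac1{16}]$ with the following property. Let $y_0\in\partial\Omega$ and let $R\le r_0$ be finite. Suppose that
\begin{equation}\label{eq.K}
\int_{B(y,2r)\cap\{d\ge\delta r\}}W\le Kr^{1-\kappa}
\end{equation}
whenever $y\in\partial\Omega$ and $B(y,4r)\subset B(y_0,R)$. Then $S(y_0,R/8)\le C_\kappa KR^{-\kappa}$.
\end{lemma}

\begin{proof}
For such $y$ and $r$, the estimates \eqref{eq.Supper}, \eqref{eq.layer} and \eqref{eq.K} give
\begin{equation}\label{eq.onestep}
S(y,r)\le C\delta S(y,4r)+CKr^{-\kappa}.
\end{equation}
Let $M$ be the supremum of $r^\kappa S(y,r)$ over all $y\in\partial\Omega$ and $r>0$ with $B(y,8r)\subset B(y_0,R)$. It is finite because $g\in L^2_{\rm loc}$. Given such a pair, cover $\Sigma(y,r)$ by at most $C(n)$ balls $B(y_i,r/8)$ with $y_i\in\Sigma(y,r)$. Since $B(y_i,4r)\subset B(y_0,R)$, we have $S(y_i,r/2)\le(r/2)^{-\kappa}M$. Applying \eqref{eq.onestep} to each pair $(y_i,r/8)$ and adding, we obtain $M\le C_\kappa\delta M+C_\kappa K$. Choose $\delta$ with $C_\kappa\delta\le\frac12$.
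\end{proof}

For stable solutions we rely on the following interior result.

\begin{theorem}[{\cite[Theorem 1.2]{CFRS20}}]\label{thm.CFRS}
Let $u\in C^2(B_1)$ be a stable solution of $-\Delta u=f(u)$ in $B_1$, with $f$ locally Lipschitz and nonnegative. Then $\|\nabla u\|_{L^2(B_{1/2})}\le C\|u\|_{L^1(B_1)}$. If $n\le9$, then also $\|u\|_{C^{\alpha_0}(\overline B_{1/2})}\le C\|u\|_{L^1(B_1)}$. Here $C$ and $\alpha_0>0$ depend only on $n$.
\end{theorem}

The first estimate and the Poincar\'e inequality bound $u$ in $H^1(B_{1/2})$. Testing the equation with $u$ times a cutoff then bounds $\int_{B_{1/4}}uf(u)$. Dilations preserve both stability and \eqref{eq.f}. Thus stable solutions satisfy \eqref{eq.H} with $A=A(n)$.

\begin{proposition}\label{prop.energy}
Let $u$ be stable. If $y\in\partial\Omega$, $16r\le r_0$ and $0<\delta\le\frac1{16}$, then
\begin{gather}
rS(y,2r)+\int_{B(y,r)}W\le Cr^{n-2}m(y,16r)^2,\label{eq.energy}\\
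\int_{B(y,r)\cap\{d<\delta r\}}W\le C\delta r^{n-2}m(y,16r)^2.\label{eq.thin}
\end{gather}
\end{proposition}

\begin{proof}
Apply Lemma \ref{lem.absorb} with $y_0=y$, $R=16r$ and $\kappa=n+3$. By \eqref{eq.bulk}, its hypothesis holds with $K=C(\int_{B(y,R)}u)^2$. This gives the bound for $S(y,2r)$. The other bounds now follow from Lemma \ref{lem.layer}.
\end{proof}

\section{Polytopes and piecewise $C^1$ domains}\label{sec.poly}

\subsection{The number of nonconical scales}

\begin{definition}
A bounded Lipschitz domain is \emph{piecewise $C^1$} if its boundary is a finite union of compact sets $\Gamma_1,\dots,\Gamma_q$, each contained in an embedded $C^1$ hypersurface.
\end{definition}

For a polytope, the $\Gamma_i$ are the facets. For any Lipschitz domain and $y\in\partial\Omega$, set
\[
\omega(y,r)=\frac1r\operatorname*{ess\,sup}_{x\in\Sigma(y,r)}|(x-y)\cdot\nu(x)|.
\]
Thus $\omega(y,r)=0$ when both $\Omega$ and its complement are star-shaped about $y$ in $B(y,r)$, that is, when $\Omega$ is a cone there. The next lemma is our version of the chain of nearest points in \cite[Lemma 4.1]{CZ24}. Since we allow a small error, we can keep the center fixed and count scales instead.

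\begin{lemma}\label{lem.count}
Let $\Omega$ be a bounded Lipschitz domain that is piecewise $C^1$ or convex, and let $0<\eps<1$. There is $N=N(\Omega,\eps)$ such that
\begin{equation}\label{eq.count}
\#\{k\in\mathbb N:\omega(y,2^{-k})>\eps\}\le N\qquad\text{for every }y\in\partial\Omega.
\end{equation}
\end{lemma}

\begin{proof}
Suppose first that $\Omega$ is piecewise $C^1$. At almost every $x\in\Gamma_i$, the vector $\nu(x)$ is normal to the hypersurface containing $\Gamma_i$. By compactness, there is $r_\eps>0$ such that $|(x-z)\cdot\nu(x)|\le\frac\eps4|x-z|$ for all these $x$ and all $z\in\Gamma_i$ with $|x-z|\le2r_\eps$.

Fix $y$, let $z_i$ be a closest point of $\Gamma_i$ to $y$, and put $d_i=|y-z_i|$. Let $r\le r_\eps$. If $\Gamma_i$ meets $B(y,r)$, then $d_i<r$, and for almost every $x\in\Gamma_i\cap B(y,r)$,
\[
|(x-y)\cdot\nu(x)|\le d_i+|(x-z_i)\cdot\nu(x)|\le d_i+\tfrac12\eps r.
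\]
Hence $\omega(y,r)>\eps$ forces $d_i<r<2d_i/\eps$ for some $i$. At most $q(2+\log_2\frac1\eps)$ dyadic radii have this property, and only finitely many $2^{-k}$ exceed $r_\eps$.

Suppose now that $\Omega$ is convex and $y=0$. The function $\Theta(r)=r^{-n}|\Omega\cap B_r|$ is bounded and nonincreasing. If $r\le r_0$ and $\omega(0,r)>\eps$, there is $x\in\Sigma(0,r)$ with $h=x\cdot\nu(x)>\eps r$. The two subsets
\[
\tfrac12(\Omega\cap B_{4r})\subset\{\xi:\xi\cdot\nu(x)<h/2\},\qquad \Omega\cap B(x,\eps r/2)\subset\{\xi:\xi\cdot\nu(x)>h/2\}
\]
of $\Omega\cap B_{2r}$ are disjoint, and the second contains a ball of radius $\ell\eps r/4$. Thus $\Theta(2r)-\Theta(4r)\ge c(n,L)\eps^n$. This can happen for only boundedly many dyadic $r$.
\end{proof}

\subsection{Shifting the center}
Moving the center upward preserves the star-shapedness of the domain \cite[Lemma 3.4]{CZ24}. We move it downward, which makes the complement of an approximate cone exactly star-shaped.

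\begin{lemma}\label{lem.shift}
Let $0\in\partial\Omega$, $r\le r_0$ and $\omega(0,r)\le\eps$. In the graph coordinates at $0$, put $z=-(\eps r/\ell)e_n$. Then, for all $\lambda>1$ close enough to $1$,
\[
z+\lambda(x-z)\in\Omega\qquad\text{for every }x\in\Omega\cap B_{r/2}.
\]
\end{lemma}

\begin{proof}
Almost everywhere on $\Sigma(0,r)$, we have
\[
(x-z)\cdot\nu\le\eps r+(\eps r/\ell)\,e_n\cdot\nu\le0.
\]
This means that $(x-z)\cdot\nabla\mathbf 1_\Omega\ge0$ in $B_r$ in the sense of distributions. Therefore $\mathbf 1_\Omega(z+\lambda(x-z))\ge\mathbf 1_\Omega(x)$ for almost every $x\in B_{r/2}$, as long as the dilated ball stays in $B_r$. The image of $\Omega\cap B_{r/2}$ is open, so it lies in the interior of $\overline\Omega$, which is $\Omega$.
\end{proof}

\section{Uniform decay of the mean value}\label{sec.decay}

In this section, $\Omega$ is a bounded Lipschitz domain, $f$ satisfies \eqref{eq.f}, and $u$ is a stable solution of \eqref{eq.main}. The first lemma does not require any regularity of $\nabla u$ at the boundary.

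\begin{lemma}\label{lem.onesided}
Let $U$ be a ball and $z\in\R^n$. Suppose that $z+\lambda(x-z)\in\Omega$ for all $x\in\Omega\cap U$ and all $\lambda>1$ close to $1$. Let $v_z=(x-z)\cdot\nabla u$. Then, for every Lipschitz function $\eta$ with compact support in $U$,
\begin{equation}\label{eq.onesided}
-2\int f(u)v_z\eta^2\le\int v_z^2|\nabla\eta|^2.
\end{equation}
\end{lemma}

\begin{proof}
Let $u^\lambda(x)=u(z+\lambda(x-z))$. In $\Omega\cap U$ we have
\[
-\Delta(u-u^\lambda)=V_\lambda(u-u^\lambda)-(\lambda^2-1)f(u^\lambda),\qquad V_\lambda=\int_0^1f'\big(u^\lambda+t(u-u^\lambda)\big)\,dt.
\]
Put $w=(u-u^\lambda)_+/(\lambda-1)$. Since $0\le(\lambda-1)w\le u$, both $w\eta$ and $w\eta^2$ belong to $H^1_0(\Omega\cap U)$. Testing with $w\eta^2$ gives
\[
\int|\nabla(w\eta)|^2-\int w^2|\nabla\eta|^2=\int V_\lambda w^2\eta^2-(\lambda+1)\int f(u^\lambda)w\eta^2.
\]
Together with $Q(w\eta)\ge0$, this yields
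\[
(\lambda+1)\int f(u^\lambda)w\eta^2\le\int w^2|\nabla\eta|^2+\int\big(V_\lambda-f'(u)\big)w^2\eta^2.
\]
As $\lambda\downarrow1$, we have $f(u^\lambda)\to f(u)$ and $V_\lambda\to f'(u)$ uniformly. Also $w\to v_z^-$ in $L^2(U)$, because $u\in H^1(\R^n)$. Hence $2\int f(u)v_z^-\eta^2\le\int(v_z^-)^2|\nabla\eta|^2$. Since $f\ge0$, this implies \eqref{eq.onesided}.
\end{proof}

In the next four statements we assume $0\in\partial\Omega$ and write
\[
v=x\cdot\nabla u,\qquad m(r)=m(0,r),\qquad J(r)=r^{-n}\int_{B_r}v^2.
\]
The quantities $m$, $J$ and $\omega$ are invariant under dilations. The weight and the constant $(n-2)(10-n)/4$ in the following proof are those of \cite{CFRS20}.

\begin{lemma}\label{lem.radial}
Let $3\le n\le9$, $r_0\ge32$ and $\omega(0,32)\le\eps\le\ell/32$. Then, for every integer $K\ge1$,
\begin{equation}\label{eq.sumJ}
\sum_{k=0}^KJ(2^{-k})\le(C+C_K\eps)\,m(32)^2.
\end{equation}
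\end{lemma}

\begin{proof}
Let $\rho=2^{-K}$ and $\eta=\zeta\max\{|x|,\rho\}^{(2-n)/2}$, where $\zeta\in C_c^\infty(B_2)$ equals $1$ in $B_1$. Define
\[
I=\big((n-2)\eta^2+x\cdot\nabla(\eta^2)\big)|\nabla u|^2-2v\,\nabla u\cdot\nabla(\eta^2)-v^2|\nabla\eta|^2.
\]
The identity \eqref{eq.rellich} with $X=\eta^2x$ reads
\[
\int I=-2\int f(u)v\eta^2-\int v^2|\nabla\eta|^2-\int_{\partial\Omega}\eta^2(x\cdot\nu)g^2.
\]
Let $\tau=32\eps/\ell\le1$ and $z=-\tau e_n$, so that $v=v_z-\tau\partial_nu$. By Lemma \ref{lem.shift}, we may use \eqref{eq.onesided} with $U=B_{16}$. We obtain
\[
\int I\le\int(v_z^2-v^2)|\nabla\eta|^2-2\tau\int F(u)\,\partial_n(\eta^2)-\int_{\partial\Omega}\eta^2(x\cdot\nu)g^2.
\]
In $B_2$ we have $|v_z^2-v^2|\le5\tau|\nabla u|^2$, $F(u)\le W$ and $|x\cdot\nu|\le32\eps$. Thus \eqref{eq.energy} with $r=2$ gives
\[
\int I\le C_K\eps\Big(\int_{B_2}W+S(0,2)\Big)\le C_K\eps\,m(32)^2.
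\]

On the other hand, a direct computation shows that
\[
\begin{aligned}
I&=(n-2)\rho^{2-n}|\nabla u|^2\ge\rho^{-n}v^2&&\text{if }|x|<\rho,\\
I&=\tfrac14(n-2)(10-n)|x|^{-n}v^2\ge|x|^{-n}v^2&&\text{if }\rho<|x|<1.
\end{aligned}
\]
If $1<|x|<2$, then $|I|\le C|\nabla u|^2$ with $C$ independent of $K$. Using \eqref{eq.energy} once more, we get
\[
\int_{B_1}\max\{|x|,\rho\}^{-n}v^2\le(C+C_K\eps)\,m(32)^2.
\]
Finally, $\sum_{k=0}^K2^{kn}\mathbf 1_{B_{2^{-k}}}\le2\max\{|x|,\rho\}^{-n}$, and \eqref{eq.sumJ} follows.
\end{proof}

It remains to control $u$ by its radial derivative. The use of the equation satisfied by $v$ for this purpose is due to Cabr\'e \cite{C22}, for convex $f$ in a half-ball. We avoid convexity by applying the Cauchy--Schwarz inequality to the form $Q$.

\begin{lemma}\label{lem.source}
If $B(x_0,2s)\subset\Omega$, then
\[
\int_{B(x_0,s)}f(u)\le Cs^{\frac n2-2}\|v\|_{L^2(B(x_0,2s))}.
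\]
\end{lemma}

\begin{proof}
Let $V=f'(u)\ge0$ and $w=v^-$. Take $\eta\in C_c^\infty(B(x_0,2s))$ with $\eta=1$ in $B(x_0,s)$ and $|\nabla^j\eta|\le Cs^{-j}$ for $j\le2$. Differentiation of the equation gives
\begin{equation}\label{eq.v}
-\Delta v-Vv=2f(u)\quad\text{in }\Omega.
\end{equation}
Testing \eqref{eq.v} with $-w\eta^2$, we find
\[
Q(w\eta)=\int w^2|\nabla\eta|^2-2\int f(u)w\eta^2\le\int w^2|\nabla\eta|^2.
\]
Moreover, $Q(\eta)\le\int|\nabla\eta|^2$ because $V\ge0$. The bilinear form of $Q$ satisfies
\[
Q(w\eta,\eta)=-\int w\eta\Delta\eta-\int Vw\eta^2,
\]
and $|Q(w\eta,\eta)|^2\le Q(w\eta)Q(\eta)$ by stability. Consequently,
\[
\int Vw\eta^2\le\|w\nabla\eta\|_{L^2}\|\nabla\eta\|_{L^2}+\int w|\eta\Delta\eta|\le Cs^{\frac n2-2}\|v\|_{L^2(B(x_0,2s))}.
\]
Now test \eqref{eq.v} with $\eta^2$. Since $-Vv\le Vw$, we get
\[
2\int f(u)\eta^2\le\int|v|\,|\Delta(\eta^2)|+\int Vw\eta^2,
\]
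and both terms obey the desired bound.
\end{proof}

\begin{lemma}\label{lem.control}
Let $n\le9$ and $32r\le r_0$. Then
\begin{equation}\label{eq.control}
m(r)^2\le\tfrac12m(32r)^2+CJ(4r).
\end{equation}
\end{lemma}

\begin{proof}
By scaling, assume $r=1$. Since $u$ vanishes in the cone $\{x_n<-L|x'|\}\cap B_2$, the Poincar\'e inequality and \eqref{eq.energy} give
\[
m(1)^2\le C\int_{B_1}|\nabla u|^2,\qquad \|u\|_{L^2(B_2)}\le C\|\nabla u\|_{L^2(B_2)}\le Cm(32).
\]
Let $\zeta\in C_c^\infty(B_2)$ be radial, with $0\le\zeta\le1$ and $\zeta=1$ in $B_1$. Then $|\nabla\zeta\cdot\nabla u|\le C|v|$. Testing the equation with $u\zeta$, we obtain
\[
\int_{B_1}|\nabla u|^2\le\int_{B_2}uf(u)+Cm(32)J(4)^{1/2}.
\]
Let $0<\delta\le\frac1{16}$. By \eqref{eq.thin}, the set $B_2\cap\{d<\delta\}$ contributes at most $C\delta\,m(32)^2$ to $\int_{B_2}uf(u)$. On $\Omega\cap B_2\cap\{d\ge\delta\}$, Theorem \ref{thm.CFRS} gives $u\le C_\delta m(32)$. By Lemma \ref{lem.source} and a covering by balls of radius $\delta/2$, the integral of $f(u)$ over this set is at most $C_\delta J(4)^{1/2}$. Altogether,
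\[
m(1)^2\le C\delta\,m(32)^2+C_\delta m(32)J(4)^{1/2}.
\]
Fix $\delta$ with $C\delta\le\frac14$ and apply Young's inequality.
\end{proof}

\begin{proposition}\label{prop.step}
Let $3\le n\le9$. There are $\eps_0\in(0,1)$ and $j_0\in\mathbb N$, depending only on $n$ and $L$, with the following property. If $r\le r_0$ and $\omega(0,r)\le\eps_0$, then
\[
m(2^{-j}r)\le\tfrac12m(r)\qquad\text{for some integer }1\le j\le j_0.
\]
\end{proposition}

\begin{proof}
By scaling, assume $r=32$. Put $a_k=m(2^{-k})^2$, so that $a_{k+1}\le4^na_k$. Adding the inequalities \eqref{eq.control} for the radii $2^{-k}$, $2\le k\le K+2$, we get
\[
\sum_{k=2}^{K+2}a_k\le\frac12\sum_{k=-3}^{K-3}a_k+C\sum_{k=0}^KJ(2^{-k}).
\]
On the right, the terms $a_k$ with $k\le1$ are at most $Cm(32)^2$, and the others are absorbed by the left side. If $\eps_0\le\ell/32$, Lemma \ref{lem.radial} then implies
\[
(K+1)\min_{2\le k\le K+2}a_k\le(C+C_K\eps_0)\,m(32)^2.
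\]
Choose first $K\ge4(C+1)$, and then $\eps_0$ with $C_K\eps_0\le1$. The claim holds with $j_0=K+7$.
\end{proof}

We can now propagate the decay through all scales, at every boundary point.

\begin{proposition}\label{prop.decay}
Let $\Omega$ be as in Theorem \ref{thm.holder}. There is $\alpha=\alpha(n,L)>0$ such that
\begin{equation}\label{eq.decay}
m(y,r)\le C(\Omega)\,r^\alpha\|u\|_{L^1(\Omega)}\qquad\text{for all }y\in\partial\Omega,\ r>0.
\end{equation}
\end{proposition}

\begin{proof}
Only small $r$ need to be considered.

\emph{Case 1: $4\le n\le9$.} Let $N=N(\Omega,\eps_0)$ be given by Lemma \ref{lem.count}, and fix a dyadic radius $\rho_0\le\min\{r_0,\frac12\}$. We define dyadic radii $\rho_0>\rho_1>\cdots$ as follows. If $\omega(y,\rho_i)\le\eps_0$, let $\rho_{i+1}$ be the radius given by Proposition \ref{prop.step}, so that $m(y,\rho_{i+1})\le\frac12m(y,\rho_i)$. Otherwise let $\rho_{i+1}=\rho_i/2$, so that $m(y,\rho_{i+1})\le2^nm(y,\rho_i)$.

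The second alternative occurs at most $N$ times, and $\rho_i\ge2^{-ij_0}\rho_0$. Hence
\[
m(y,\rho_i)\le2^{(n+1)N}2^{-i}m(y,\rho_0)\le2^{(n+1)N}(\rho_i/\rho_0)^{1/j_0}m(y,\rho_0).
\]
For $\rho_{i+1}<r\le\rho_i$, we have $\rho_i\le2^{j_0}r$ and $m(y,r)\le2^{nj_0}m(y,\rho_i)$. This proves \eqref{eq.decay} with $\alpha=1/j_0$.

\emph{Case 2: $n\le3$.} Let $r\le r_0$. By \eqref{eq.energy} and \eqref{eq.Slower}, the function $g$ satisfies the reverse H\"older inequality
\[
S(y,r/32)\le Cr^{n-3}m(y,r/4)^2\le Cr^{1-n}\Big(\int_{\Sigma(y,r)}g\Big)^2.
\]
For $\theta\le\frac1{32}$, split the last integral at the radius $\theta r$ and use the Cauchy--Schwarz inequality. This gives
\[
S(y,\theta r)\le C\theta^{n-1}S(y,\theta r)+C\big(S(y,r)-S(y,\theta r)\big).
\]
Fix $\theta$ with $C\theta^{n-1}\le\frac12$. Then $S(y,\theta r)\le\frac{2C}{2C+1}S(y,r)$. Iteration and \eqref{eq.energy} yield $S(y,r)\le C(\Omega)r^{2\alpha}\|u\|_{L^1(\Omega)}^2$ for $r\le r_0/8$. Since $m(y,r)^2\le Cr^{3-n}S(y,4r)$ and $n\le3$, \eqref{eq.decay} follows.
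\end{proof}

Case 1 uses \eqref{eq.count} only for $\eps=\eps_0$. Since $\omega(y,r)\le2L$ for $r\le r_0$, it also applies to every bounded Lipschitz domain with $L\le\frac12\eps_0(n,1)$.

\section{Global estimates}\label{sec.final}

In this section the constants may depend on $\Omega$.

\subsection{Stable and extremal solutions}

\begin{proof}[Proof of Theorem \ref{thm.holder}]
We may assume that $\alpha\le\alpha_0$ in \eqref{eq.decay}. Let $x\in\Omega$, put $d=d(x)$, and let $y\in\partial\Omega$ be a closest point to $x$. Theorem \ref{thm.CFRS} in $B(x,d)\subset B(y,2d)$ and Proposition \ref{prop.decay} give
\begin{equation}\label{eq.whitney}
u(x)+d^\alpha[u]_{C^\alpha(B(x,d/2))}\le Cm(y,2d)\le Cd^\alpha\|u\|_{L^1(\Omega)}.
\end{equation}
Let $x,x'\in\Omega$ with $d(x')\le d(x)$. If $|x-x'|<d(x)/2$, we use the seminorm in \eqref{eq.whitney}. Otherwise $d(x')\le d(x)\le2|x-x'|$, and we use the pointwise bound at both points. In either case, $|u(x)-u(x')|\le C|x-x'|^\alpha\|u\|_{L^1(\Omega)}$.
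\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.energy}]
Cover $\partial\Omega$ by finitely many balls $B(y,r_0/16)$ with $y\in\partial\Omega$, and apply \eqref{eq.energy} in each. The rest of $\Omega$ is a compact set, on which we use \eqref{eq.H}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.extremal}]
We first recall why $u_\lambda$ is stable. A minimizer of $\int(\frac12|\nabla w|^2-\lambda F(w))$ over $\{w\in H^1_0(\Omega):0\le w\le u_\lambda\}$ solves the equation, because $0$ is a subsolution and $u_\lambda$ is a supersolution. By minimality it equals $u_\lambda$. For $\xi\in C_c^\infty(\Omega)$ and small $t>0$, the function $u_\lambda-t|\xi|$ is a competitor. The second variation then gives \eqref{eq.stable} for the nonlinearity $\lambda f$.

By Theorems \ref{thm.holder} and \ref{thm.energy}, it now suffices to bound $\|u_\lambda\|_{L^1}$ for $\lambda^*/2\le\lambda<\lambda^*$. Let $(\mu_1,\varphi_1)$ be the first Dirichlet eigenpair, with $\varphi_1>0$. We have $\lambda f(t)\ge2\mu_1t-C_f$, so testing with $\varphi_1$ gives $\int u_\lambda\varphi_1\le C_f$. The Hopf lemma is not available here. Instead, Theorem \ref{thm.energy} and the Poincar\'e inequality give
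\[
\|u_\lambda\|_{L^1}\le C_\delta\int u_\lambda\varphi_1+|\Omega\cap\{d<\delta\}|^{1/2}\|u_\lambda\|_{L^2}\le C_{\delta,f}+C\delta^{1/2}\|u_\lambda\|_{L^1}.
\]
Choose $\delta$ small and let $\lambda\uparrow\lambda^*$. When $u^*$ is bounded, it lies in $C^2(\Omega)$ by interior regularity.
\end{proof}

\subsection{Subcritical equations}
For $p>1$ with $(n-2)p<n+2$, we use two known facts about nonnegative classical solutions of $-\Delta u=u^p$. In $\R^n$, the only such solution is zero \cite{GS81a}. In any domain $\Omega\ne\R^n$, every such solution satisfies
\begin{equation}\label{eq.PQS}
u+d\,|\nabla u|\le C(n,p)\,d^{-\beta},\qquad\beta=\frac2{p-1};
\end{equation}
see \cite[Theorem 2.3]{PQS07}.

\begin{proof}[Proof of Theorem \ref{thm.GS}]
(i) If $B(x,s)\subset\Omega$, then \eqref{eq.PQS} gives $u^{p-1}\le Cs^{-2}$ in $B(x,3s/4)$. The local boundedness and Caccioppoli estimates for the linear equation $-\Delta u=(u^{p-1})u$ therefore give \eqref{eq.H}, with $A=A(n,p)$. Again by \eqref{eq.PQS}, we have $W\le Cd^{-2\beta-2}$. Hence \eqref{eq.K} holds for all $y\in\partial\Omega$ and all $r>0$, with
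\[
\kappa=2\beta+3-n>1
\]
and $K=K(n,p,L)$. Lemma \ref{lem.absorb} yields $S(y_0,R/8)\le CR^{-\kappa}$ for every $R>0$. Letting $R\to\infty$, we find $g=0$. Then $u=0$ by \eqref{eq.Slower}.

(ii) We follow the blow-up argument of \cite{GS81b}. Suppose that $u_j$ are solutions with $M_j=\max u_j=u_j(x_j)\to\infty$ and $x_j\to x_0\in\overline\Omega$. Put
\[
s_j=M_j^{-(p-1)/2},\qquad w_j(x)=M_j^{-1}u_j(x_j+s_jx),\qquad\Omega_j=s_j^{-1}(\Omega-x_j).
\]
Then $0\le w_j\le w_j(0)=1$, and $-\Delta w_j=a(x_0)w_j^p+o(1)$ in $\Omega_j$, uniformly on bounded sets. The domains $\Omega_j$ satisfy a uniform exterior cone condition, so the $w_j$ are locally uniformly H\"older continuous in $\R^n$. Along a subsequence, $w_j\to w$ locally uniformly.

Passing to a further subsequence, either $d(x_j)/s_j\to\infty$ and $\Omega_j\to\R^n$, or, by the Arzel\`a--Ascoli theorem, $\Omega_j$ converges to a rotated Lipschitz epigraph. The function $w$ solves $-\Delta w=a(x_0)w^p$ in the limit domain and vanishes outside it. Since $w(0)=1$, the function $a(x_0)^{1/(p-1)}w$ contradicts either \cite{GS81a} or part (i).
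\end{proof}

\appendix
\section{Proof of Lemma \ref{lem.rellich}}

We use the $L^2$ regularity theorem of Jerison--Kenig \cite{JK81} and Verchota \cite{V84}. Let $D$ be a bounded Lipschitz domain with connected boundary, and let $h$ be harmonic in $D$ with Lipschitz boundary values. Then the nontangential maximal function of $\nabla h$ is in $L^2(\partial D)$, and $\nabla h$ has nontangential limits almost everywhere. The tangential part of the limit is the tangential gradient of the boundary values.

\textbf{Step 1}: Bounded right-hand sides. Let $w\in H^1_0(D)$ and $\Delta w\in L^\infty(D)$. Then $w$ is the sum of a Newtonian potential in $C^1(\R^n)$ and a harmonic function as above. So $\nabla w$ has a square integrable nontangential maximal function, and its limit is $(\partial_\nu w)\nu$. Integrate the identities
\begin{gather*}
\dv\big(2(X\cdot\nabla w)\nabla w-|\nabla w|^2X\big)=2(X\cdot\nabla w)\Delta w+2\nabla w\cdot(DX)\nabla w-|\nabla w|^2\dv X,\\
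\dv(\psi\nabla w-w\nabla\psi)=\psi\Delta w-w\Delta\psi
\end{gather*}
over the smooth approximating subdomains of \cite[Theorem 1.12]{V84}. Dominated convergence gives \eqref{eq.rellich} and \eqref{eq.green} in $D$, with $w$ and $-\Delta w$ in place of $u$ and $f(u)$.

\textbf{Step 2}: Square integrable right-hand sides. Choosing $X$ with $X\cdot\nu\ge c>0$ on $\partial D$, we get $\|\partial_\nu w\|_{L^2(\partial D)}\le C(D)\|\Delta w\|_{L^2(D)}$. By density, both identities extend to all $w\in H^1_0(D)$ with $\Delta w\in L^2(D)$.

Finally, take $w=\chi u$, where $\chi\in C_c^\infty(B(y,2r_0))$ equals $1$ near the supports of $X$ and $\psi$. Let $D=\{|x'|<R,\ \phi(x')<x_n<H\}$, with $R$ and then $H$ large. Then $w\in H^1_0(D)$ and $\Delta w\in L^2(D)$, and the lemma follows. \qed

\begin{thebibliography}{99}

\bibitem{BFS25}
N.~Beuvin, A.~Farina, and B.~Sciunzi.
\newblock Monotonicity for solutions to semilinear problems in epigraphs.
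\newblock Preprint, 2025.

\bibitem{B03}
H.~Brezis.
\newblock Is there failure of the inverse function theorem?
\newblock In {\em Morse theory, minimax theory and their applications to nonlinear differential equations}, pages 23--33. Int. Press, Somerville, MA, 2003.

\bibitem{BV97}
H.~Brezis and J.~L. V\'azquez.
\newblock Blow-up solutions of some nonlinear elliptic problems.
\newblock {\em Rev. Mat. Univ. Complut. Madrid}, 10:443--469, 1997.

\bibitem{C10}
X.~Cabr\'e.
\newblock Regularity of minimizers of semilinear elliptic problems up to dimension 4.
\newblock {\em Comm. Pure Appl. Math.}, 63:1362--1380, 2010.

\bibitem{C22}
X.~Cabr\'e.
\newblock A quantitative proof of the H\"older regularity of stable solutions to semilinear elliptic equations.
\newblock Preprint, 2022.

\bibitem{CFRS20}
X.~Cabr\'e, A.~Figalli, X.~Ros-Oton, and J.~Serra.
\newblock Stable solutions to semilinear elliptic equations are smooth up to dimension 9.
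\newblock {\em Acta Math.}, 224:187--252, 2020.

\bibitem{CZ24}
Y.~Cai and J.~Zhuge.
\newblock The sharp estimate of nodal sets for Dirichlet Laplace eigenfunctions in polytopes.
\newblock {\em arXiv:2403.00279}, 2024.

\bibitem{CR75}
M.~G. Crandall and P.~H. Rabinowitz.
\newblock Some continuation and variational methods for positive solutions of nonlinear elliptic eigenvalue problems.
\newblock {\em Arch. Ration. Mech. Anal.}, 58:207--218, 1975.

\bibitem{DQ23}
W.~Dai and G.~Qin.
\newblock Method of scaling spheres: Liouville theorems in inner or outer generalized radially convex domains, blowing-up analysis on domains with not $C^1$-smooth boundary and other applications.
\newblock Preprint, 2023.

\bibitem{D11}
L.~Dupaigne.
\newblock {\em Stable solutions of elliptic partial differential equations}.
\newblock Chapman \& Hall/CRC, Boca Raton, FL, 2011.

\bibitem{E24}
I.~U. Erneta.
\newblock Boundary H\"older continuity of stable solutions to semilinear elliptic problems in $C^{1,1}$ domains.
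\newblock {\em J. Reine Angew. Math.}, 2024.

\bibitem{EL82}
M.~J. Esteban and P.-L. Lions.
\newblock Existence and non-existence results for semilinear elliptic problems in unbounded domains.
\newblock {\em Proc. Roy. Soc. Edinburgh Sect. A}, 93:1--14, 1982.

\bibitem{GS81a}
B.~Gidas and J.~Spruck.
\newblock Global and local behavior of positive solutions of nonlinear elliptic equations.
\newblock {\em Comm. Pure Appl. Math.}, 34:525--598, 1981.

\bibitem{GS81b}
B.~Gidas and J.~Spruck.
\newblock A priori bounds for positive solutions of nonlinear elliptic equations.
\newblock {\em Comm. Partial Differential Equations}, 6:883--901, 1981.

\bibitem{JK81}
D.~S. Jerison and C.~E. Kenig.
\newblock The Neumann problem on Lipschitz domains.
\newblock {\em Bull. Amer. Math. Soc. (N.S.)}, 4:203--207, 1981.

\bibitem{MR07}
P.~J. McKenna and W.~Reichel.
\newblock A priori bounds for semilinear equations and a new class of critical exponents for Lipschitz domains.
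\newblock {\em J. Funct. Anal.}, 244:220--246, 2007.

\bibitem{N00}
G.~Nedev.
\newblock Regularity of the extremal solution of semilinear elliptic equations.
\newblock {\em C. R. Acad. Sci. Paris S\'er. I Math.}, 330:997--1002, 2000.

\bibitem{PQS07}
P.~Pol\'a\v{c}ik, P.~Quittner, and P.~Souplet.
\newblock Singularity and decay estimates in superlinear problems via Liouville-type theorems. I. Elliptic equations and systems.
\newblock {\em Duke Math. J.}, 139:555--579, 2007.

\bibitem{S96}
L.~Simon.
\newblock {\em Theorems on regularity and singularity of energy minimizing maps}.
\newblock Birkh\"auser, Basel, 1996.

\bibitem{V84}
G.~Verchota.
\newblock Layer potentials and regularity for the Dirichlet problem for Laplace's equation in Lipschitz domains.
\newblock {\em J. Funct. Anal.}, 59:572--611, 1984.

\bibitem{Vi13}
S.~Villegas.
\newblock Boundedness of extremal solutions in dimension 4.
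\newblock {\em Adv. Math.}, 235:126--133, 2013.

\end{thebibliography}
\end{document}
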